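\documentclass[nosumlimits,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\allowdisplaybreaks

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[A subexponential bound in Ado's theorem]{Pre-Hopf envelopes and a subexponential bound in Ado's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

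\begin{abstract}\noindent
An enveloping algebra $U(\g)$ need not be the subadjacent Hopf algebra of a Yetter--Drinfeld pre-Hopf algebra, but it always embeds in one. The size of the smallest such envelope is governed by the least dimension $\mu(\g)$ of a faithful representation of $\g$, for which the known general upper bounds are exponential in $n=\dim\g$. We prove that $\mu(\g)\le\exp(O(n^{8/9}\log n))$ for all complex Lie algebras, and for all nilpotent Lie algebras over any field. This follows from a structure theorem: every nilpotent Lie algebra of dimension $n$ has an ideal whose codimension and nilpotency class are both $O(n^{8/9})$. We also construct nilpotent Lie algebras in positive characteristic with $\mu(\g)\ge\exp(cn^{1/3})$. Hence the best bound for nilpotent Lie algebras that is valid over all fields lies between two stretched exponentials. We give applications to braces and to torsion-free nilpotent groups.
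\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent Li, Sheng and Tang \cite{LST} defined post-Hopf algebras as the Hopf-theoretic form of post-Lie algebras. Sciandra \cite{Sc} extended their theory beyond the cocommutative case by means of Yetter--Drinfeld post-Hopf algebras, which are equivalent to the Yetter--Drinfeld braces of \cite{FS}. Such a structure $H$ has a subadjacent Hopf algebra $H_{\rightharpoonup}$ carrying a solution of the braid equation. By a theorem of Li \cite{Li}, the solution is involutive exactly when $H$ is a Yetter--Drinfeld \emph{pre}-Hopf algebra.

These equivalences do not say which Hopf algebras occur as $H_{\rightharpoonup}$ in the involutive case, and that question contains two well-known problems. For enveloping algebras it is the existence problem for pre-Lie structures, raised by Milnor \cite{Mi} in affine geometry. For group algebras it is the problem of recognising the multiplicative groups of braces \cite{CJR}. Benoist \cite{Be} and Bachiller \cite{Ba} showed that even nilpotent Lie algebras and $p$-groups may admit no such structure. What survives is an embedding theorem: $U(\g)$ is always contained in the subadjacent Hopf algebra of some pre-Hopf algebra. One then wants to know how large this envelope has to be.

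Up to a square, the answer is the least dimension $\mu(\g)$ of a faithful representation of $\g$, so we arrive at the quantitative form of Ado's theorem. Let $\g$ be nilpotent of dimension $n$ and class $c$. Birkhoff \cite{Bi} proved that $\mu(\g)\le 1+n+\dots+n^{c}$, de Graaf \cite{dG} that $\mu(\g)\le\binom{n+c}{c}$, and Burde \cite{Bu} that $\mu(\g)\le 3\cdot 2^{n}/\sqrt n$. Burde and Moens \cite{BM} extended the last estimate to arbitrary complex Lie algebras, using a construction of Neretin \cite{Ne}; see \cite{Zo} for principal ideal domains. Moens \cite{Mo} bounded $\mu(\g)$ in terms of the codimension and the class of a nilpotent ideal. Much better estimates are available for special families, and the general growth problem is recorded, for instance, in \cite{CR}. To our knowledge no general bound of the form $2^{o(n)}$ was known.
\vskip 10pt

\noindent In this paper we prove that
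\begin{equation}\label{eq:upper}
\mu(\g)\le n+(n+1)^{75\,n^{8/9}}
\end{equation}
for every complex Lie algebra of dimension $n$, and for every nilpotent Lie algebra of dimension $n$ over any field. We also show that a bound which holds over all fields cannot be of a smaller type. Namely, if $\mu(n)$ is the maximum of $\mu(\g)$ over all fields and all nilpotent Lie algebras of dimension at most $n$, then there are constants $c_1,c_2>0$ such that, for large $n$,
\begin{equation}\label{eq:twosided}
\exp\big(c_1\,n^{1/3}\big)\le\mu(n)\le\exp\big(c_2\,n^{8/9}\log n\big).
\end{equation}

The paper is organised as follows. In Section \ref{sec:prelim} we relate pre-Hopf envelopes to faithful representations and collect the facts that we need. Section \ref{sec:ideals} contains the main new ingredient, Theorem \ref{thm:structure}: a nilpotent Lie algebra of dimension $n$ has an ideal, stable under all automorphisms, whose codimension and class are both $O(n^{8/9})$. The ideal is obtained by minimising a convex function of weights on a basis. If a product of very large weight were non-zero, the small dimension of the Lie algebra would force a few basis vectors to carry a fixed proportion of every heaviest product, and lowering their weights would contradict minimality. In Section \ref{sec:upper} we deduce \eqref{eq:upper} and its consequences for pre-Hopf envelopes, braces and nilpotent groups. In Section \ref{sec:lower} we construct the examples giving the lower bound in \eqref{eq:twosided}. We do not determine the exact exponent in \eqref{eq:twosided}, and our lower bound says nothing about characteristic zero.
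\vskip 10pt

\noindent\textit{Notations and conventions}.
The ground field $\Bbbk$ is arbitrary unless otherwise stated, and Lie algebras denoted by $\g$ or $\h$ are finite-dimensional. Gradings are indexed by real numbers. If $V=\bigoplus_t V_t$ and $I\subseteq\mathbb R$, we put $V_I=\bigoplus_{t\in I}V_t$ and $V_{<\tau}=V_{(-\infty,\tau)}$. A functional on $V$ is homogeneous of degree $t$ if it vanishes on $V_{t'}$ for all $t'\ne t$. For a functional $\xi$ and an operator $a$ we write $\xi a=\xi\circ a$. If $\Xx$ is a set of operators, $\Xx V$ is the sum of their images.

\section{Preliminaries}\label{sec:prelim}

\noindent We recall here the structures mentioned in the introduction, together with two standard tools.\medskip

\noindent\textbf{Pre-Lie algebras and pre-Hopf envelopes}.
A \textit{pre-Lie algebra} is a vector space $\fp$ with a bilinear product $\rightharpoonup$ such that
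\[
(x\rightharpoonup y-y\rightharpoonup x)\rightharpoonup z=x\rightharpoonup(y\rightharpoonup z)-y\rightharpoonup(x\rightharpoonup z).
\]
The commutator of $\rightharpoonup$ defines the \textit{subadjacent Lie algebra} $\fp_{\rightharpoonup}$. Associative algebras are pre-Lie algebras. We denote by $\pi(\g)$ the least dimension of a pre-Lie algebra $\fp$ such that $\g$ embeds in $\fp_{\rightharpoonup}$. Thus $\g$ has a compatible pre-Lie product exactly when $\pi(\g)=\dim\g$.

A \textit{Yetter--Drinfeld post-Hopf algebra} is an algebra $(H,\cdot)$ which is also a coalgebra, together with a coalgebra map $\rightharpoonup\colon H\otimes H\to H$ satisfying the axioms of \cite[Section 3]{Sc}. We only use the following facts proved there.
\begin{itemize}
\item[1)] The product $x\bullet y=x_1\cdot(x_2\rightharpoonup y)$ makes $H$ a Hopf algebra $H_{\rightharpoonup}$, and $(H,\cdot)$ is a Hopf algebra in the category of Yetter--Drinfeld modules over $H_{\rightharpoonup}$. When $(H,\cdot)$ is braided commutative, $H$ is called a \textit{Yetter--Drinfeld pre-Hopf algebra}.
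\item[2)] The space $P(H)$ of primitive elements is a post-Lie algebra under $\rightharpoonup$ and the commutator of $\cdot$, and the braiding restricts to the flip on $P(H)\otimes P(H)$. In particular, $P(H)$ is a pre-Lie algebra when $H$ is a Yetter--Drinfeld pre-Hopf algebra.
\end{itemize}

\begin{definition}
A \textbf{pre-Hopf envelope} of $\g$ is a Yetter--Drinfeld pre-Hopf algebra $H$ together with an injective morphism of Hopf algebras $U(\g)\to H_{\rightharpoonup}$.
\end{definition}

The inequalities in the next statement are classical.

\begin{proposition}\label{prop:envelope}
We have $\mu(\g)-1\le\pi(\g)\le\mu(\g)^2$. In characteristic zero, $\pi(\g)$ is the least value of $\dim P(H)$ over all pre-Hopf envelopes $H$ of $\g$.
\end{proposition}

\begin{proof}
The Lie algebra $\fp_{\rightharpoonup}$ acts faithfully on $\fp\oplus\Bbbk$ by $x(y,c)=(x\rightharpoonup y+cx,0)$. Conversely, a faithful module $M$ embeds $\g$ in the associative algebra $\mathrm{End}(M)$. This proves the inequalities.

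If $H$ is a pre-Hopf envelope, then $\g\subseteq P(H)$. For primitive $x,y$ we have $x\bullet y=x\cdot y+x\rightharpoonup y$ and $x\cdot y=y\cdot x$, so $\g$ is a subalgebra of $P(H)_{\rightharpoonup}$. Conversely, in characteristic zero the product of a pre-Lie algebra $\fp$ extends to a cocommutative pre-Hopf structure on the symmetric algebra $S(\fp)$, with subadjacent Hopf algebra $U(\fp_{\rightharpoonup})$, see \cite{OG,LST}. Its space of primitive elements is $\fp$.
\end{proof}

\noindent\textbf{Reduction to nilpotent Lie algebras}.
To pass from nilpotent to arbitrary complex Lie algebras we use the following result.

\begin{theorem}[{\cite{Ne}, \cite[Section 4.1]{BM}}]\label{thm:neretin}
Let $\g$ be a complex Lie algebra with solvable radical $\mathfrak r$ and nilradical $\mathfrak n$, and put $\fq=\g/\mathfrak n$. Then $\g$ embeds in a semidirect product $\fq\ltimes\h$, where $\h$ is nilpotent and $\dim\h=\dim\mathfrak r$.
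\end{theorem}

The Lie algebra $\fq$ is reductive. Hence $\mu(\fq)\le\dim\fq$: take the adjoint action on $[\fq,\fq]$ together with a basis of characters.\medskip

\noindent\textbf{Filtrations and symbols}.
An increasing filtration of a finite-dimensional space $V$ will always be of the form $F_\gamma=\mathrm{span}\{e_i:\gamma_i\le\gamma\}$, for some basis $(e_i)$ and real numbers $\gamma_i$. Such a basis is called \textit{adapted}. Any two filtrations have a common adapted basis. We put $\mathrm{gr}\,V=\bigoplus_\gamma F_\gamma/F_{<\gamma}$. An operator $a$ with $aF_\gamma\subseteq F_{\gamma+\delta}$ for all $\gamma$ induces an operator $\sigma_\delta(a)$ of degree $\delta$ on $\mathrm{gr}\,V$, called a \textit{symbol} of $a$. Decreasing filtrations are treated by changing signs.

\begin{lemma}\label{lem:symbols}
Let $\fl\subseteq\mathfrak{gl}(V)$ be a Lie subalgebra. The symbols of the elements of $\fl$ span a Lie algebra of dimension at most $\dim\fl$.
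\end{lemma}

\begin{proof}
Let $\fl_\delta$ be the subspace of $\fl$ on which $\sigma_\delta$ is defined. These subspaces increase with $\delta$, and $\sigma_\delta$ is a linear map on $\fl_\delta$ which vanishes on $\fl_{\delta'}$ for $\delta'<\delta$. Hence $\sum_\delta\dim\sigma_\delta(\fl_\delta)\le\dim\fl$. Finally, $[\sigma_\delta(a),\sigma_{\delta'}(a')]=\sigma_{\delta+\delta'}([a,a'])$.
\end{proof}

\section{Large ideals of small nilpotency class}\label{sec:ideals}

\noindent We say that $\g$ acts \textit{nilpotently} on $V$ if all sufficiently long products of elements of $\g$ act as zero. This section is devoted to the following result, in which $\fa^{k+1}V$ is the span of the vectors $a_1\cdots a_{k+1}w$ with $a_i\in\fa$ and $w\in V$.

\begin{theorem}\label{thm:structure}
Let $\g$ act nilpotently on $V\neq0$, with $\dim\g\le n$ and $\dim V\le n$. There are an integer $k\le 37\,n^{8/9}$ and an ideal $\fa$ of $\g$ such that
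\[
\dim\g/\fa\le k\qquad\text{and}\qquad\fa^{k+1}V=0.
\]
If $V$ is the adjoint module, $\fa$ can be chosen stable under all automorphisms of $\g$.
\end{theorem}

\subsection{Graded actions}
We first work in a graded setting, to which the theorem will be reduced in Subsection \ref{sub:weights}.

\begin{definition}\label{def:graded}
A \textbf{graded action of size $n$} consists of finite-dimensional graded spaces
\[
L=\bigoplus_{0<v\le1}L_v,\qquad V=\bigoplus_{t\ge0}V_t,
\]
and a linear map $L\to\mathrm{End}(V)$ with $L_vV_t\subseteq V_{t+v}$, such that:
\begin{itemize}
\item[1)] $V_t\subseteq LV$ for all $t\ge1$;
\item[2)] both $V$ and the Lie subalgebra of $\mathfrak{gl}(V)$ generated by the image of $L$ have dimension at most $n$.
\end{itemize}
\end{definition}

Throughout this subsection $(L,V)$ is a graded action of size $n$, $\tau$ is a positive integer, and
\begin{equation}\label{eq:d}
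d:=\dim V_{<\tau}+\frac n\tau .
\end{equation}
The Lie bracket enters through the following lemma. It says that a few elements of \emph{any} homogeneous basis of $L$ are enough to generate $V$.

\begin{lemma}\label{lem:few}
Every homogeneous basis $\Bb$ of $L$ has a subset $\Xx$ with $|\Xx|\le d$ and $V_t\subseteq\Xx V$ for all $t\ge1$.
\end{lemma}

\begin{proof}
We choose $y_1,y_2,\ldots\in\Bb$ successively. Put $\Xx_i=\{y_1,\dots,y_i\}$, and let $\fl_i\subseteq\mathfrak{gl}(V)$ be the Lie algebra generated by the image of $\Xx_i$. If $V_t\subseteq\Xx_{i-1}V$ for all $t\ge1$, we stop. Otherwise let $t_i\ge1$ be the least degree for which this fails. Choose a non-zero functional $\xi$, homogeneous of degree $t_i$, with
\begin{equation}\label{eq:kill}
\xi x=0\quad\text{for all }x\in\Xx_{i-1}.
\end{equation}
By 1) of Definition \ref{def:graded} there is $y_i\in\Bb$ with $\xi y_i\ne0$. Clearly $y_i\notin\Xx_{i-1}$, so the process terminates.

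Each step with $t_i<\tau$ increases the dimension of $\Xx_iV\cap V_{<\tau}$. Thus there are at most $\dim V_{<\tau}$ such steps.

Suppose that $t_i\ge\tau$. By the minimality of $t_i$ and induction on the degree, $V_{<t_i}$ is spanned by vectors $x_r\cdots x_1w$ with $x_1,\dots,x_r\in\Xx_{i-1}$ and $w\in V_{<1}$ homogeneous. For one of them we have $\xi(y_ix_r\cdots x_1w)\ne0$. Comparing degrees gives $t_i<r+2$, so $r+1\ge\tau$. Consider the elements
\[
z_r=y_i,\qquad z_{j-1}=[z_j,x_j]\quad(1\le j\le r)
\]
of $\fl_i$. By \eqref{eq:kill} we have $\xi[a,x_j]=\xi ax_j$ for every operator $a$, and therefore
\[
\xi z_j=\xi\,y_ix_r\cdots x_{j+1}\ne0\qquad(0\le j\le r).
\]
These functionals have distinct degrees, so they are linearly independent. On the other hand, $\xi\,\fl_{i-1}=0$ by \eqref{eq:kill}. Hence $z_0,\dots,z_r$ are linearly independent modulo $\fl_{i-1}$, and $\dim\fl_i\ge\dim\fl_{i-1}+\tau$. So there are at most $n/\tau$ steps with $t_i\ge\tau$.
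\end{proof}

We now apply this to a basis adapted to a family of functionals.

\begin{lemma}\label{lem:round}
Let $L=X\oplus Y$ be a graded decomposition. Let $\Xi$ be a set of non-zero homogeneous functionals of degree at least $1$, such that $\xi X=0$ and $\dim\xi Y\le h$ for all $\xi\in\Xi$. Then there is a graded subspace $Y'\subseteq Y$ with
\[
\dim Y/Y'\le dh\qquad\text{and}\qquad\xi Y'\ne\xi Y\quad\text{for all }\xi\in\Xi.
\]
\end{lemma}

\begin{proof}
By 1) of Definition \ref{def:graded}, $\xi Y\ne0$ for all $\xi\in\Xi$. Choose a longest sequence $\xi_1,\dots,\xi_k$ in $\Xi$ such that
\[
Y\longrightarrow\xi_1Y\oplus\dots\oplus\xi_kY,\qquad y\longmapsto(\xi_1y,\dots,\xi_ky),
\]
is surjective, and let $Y'$ be its kernel. If $\xi Y'=\xi Y$ for some $\xi\in\Xi$, we could append $\xi$ to the sequence. So $\xi Y'\ne\xi Y$ for all $\xi\in\Xi$. Since $\dim Y/Y'\le kh$, it remains to show that $k\le d$.

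Each $\xi_i$ is homogeneous, so the map above is the direct sum over $v$ of the maps $Y_v\to\bigoplus_i\xi_iY_v$. Splitting these surjections gives a graded decomposition
\[
Y=Y'\oplus Z_1\oplus\dots\oplus Z_k,\qquad \xi_iZ_j=0\quad\text{for }i\ne j.
\]
Let $\Bb$ be a union of homogeneous bases of $X,Y',Z_1,\dots,Z_k$, and let $\Xx\subseteq\Bb$ be given by Lemma \ref{lem:few}. The functional $\xi_i$ does not vanish on $\Xx V$, and $\xi_ix=0$ for every $x\in\Bb$ outside $Z_i$. Thus $\Xx$ meets each $Z_i$, and $k\le|\Xx|\le d$.
\end{proof}

Given a graded decomposition $L=X\oplus Y$, a \textit{path} is a sequence $(w;x_1,\dots,x_r)$ of non-zero homogeneous elements, with $w\in V_{<1}$ and each $x_j$ in $X$ or in $Y$. Its \textit{value} is $x_r\cdots x_1w$. We say that the $j$-th step \textit{lands} at $\deg w+\deg x_1+\dots+\deg x_j$. The \textit{degree} of the path is $\deg w+\sum_j\deg x_j$, and its \textit{cost} is the sum of the degrees of those $x_j$ which lie in $X$. The next result finds a small subspace $X$ which every long path must use often.

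\begin{proposition}\label{prop:cut}
Let $q$ be a positive integer. There is a graded decomposition $L=X\oplus Y$ with
\[
\dim X\le 2d\,(n/q)^3,
\]
such that every path of degree at least $8q$ with non-zero value has cost at least $q$.
\end{proposition}

\begin{proof}
For $1\le s\le4q$ consider the intervals
\[
I_s=[2s-1,2s+1)\subseteq J_s=[2s-2,2s+1).
\]
A real number lies in at most two of the $J_s$, so $\sum_s\dim V_{J_s}\le2n$. Put $h=n/q$. Fewer than $2q$ indices satisfy $\dim V_{J_s}>h$, so we can fix a set $T$ of $2q$ indices with $\dim V_{J_s}\le h$.

Let $\mathrm{pr}_s\colon V\to V_{I_s}$ be the projection. For a graded subspace $Y\subseteq L$ put
\[
Y|_s=\{\mathrm{pr}_s\circ y: y\in Y\},\qquad\Psi(Y)=\sum_{s\in T}\dim Y|_s .
\]
Elements of $L$ raise degrees by at most $1$, so $Y|_s$ embeds in $\mathrm{Hom}(V_{J_s},V_{I_s})$. Hence $0\le\Psi(Y)\le2qh^2$. We shall prove the following statement.
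\begin{itemize}
\item[$(*)$] Let $L=X\oplus Y$ be a graded decomposition admitting a path of degree at least $8q$, of cost less than $q$, and with non-zero value. Then there is a graded subspace $Y'\subseteq Y$ with $\dim Y/Y'\le dh$ and $\Psi(Y')\le\Psi(Y)-q$.
\end{itemize}
This implies the proposition. Start with $Y=L$ and, as long as such a path exists, replace $Y$ by $Y'$ and $X$ by a graded complement of $Y'$. There are at most $2h^2$ replacements, so at the end $\dim X\le2dh^3$.

To prove $(*)$, let $F_\gamma\subseteq V$ be the span of the values of the paths of cost at most $\gamma$. By 1) of Definition \ref{def:graded} this is a filtration of $V$ by graded subspaces. Write
\[
\overline V=\mathrm{gr}\,V=\bigoplus_{t,\gamma}\overline V_{t,\gamma},
\]
where $t$ is the degree and $\gamma$ the cost. Let $y\in Y$ act on $\overline V$ by $\sigma_0(y)$, and $x\in X_v$ by $\sigma_v(x)$. We have $\overline V_{<1}=V_{<1}$, concentrated in cost $0$. For $t\ge1$,
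\begin{equation}\label{eq:span}
\overline V_{t,\gamma}=\sum_vX_v\overline V_{t-v,\gamma-v}+\sum_vY_v\overline V_{t-v,\gamma}.
\end{equation}
Together with Lemma \ref{lem:symbols}, this shows that $(L,\overline V)$, graded by $t$, is a graded action of size $n$. Since $\dim\overline V_t=\dim V_t$, it has the same constant $d$.

Call $s$ \textit{idle} if $\overline V_{I_s}\subseteq X\overline V$. We claim that fewer than $q$ indices are idle. If $s$ is idle and $t\in I_s$, the second sum in \eqref{eq:span} can be omitted. By induction on $t$, the space $\overline V_{t,\gamma}$ is therefore spanned by the values, computed in $\overline V$, of paths of degree $t$ and cost $\gamma$ with the following property: every step landing in $I_s$, for $s$ idle, belongs to $X$. By the hypothesis of $(*)$, $\overline V_{t,\gamma}\ne0$ for some $t\ge8q$ and $\gamma<q$. So there is such a path with this degree and cost.

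Consider the steps of this path which land in a given $I_s$. They exist, because the path starts below $1$, ends at or above $2s$, and has steps of degree at most $1$. The first of them starts below $2s-1$. The last lands at or above $2s$, since either it ends the path or the next step lands at or above $2s+1$. Their total degree is thus greater than $1$. The intervals $I_s$ are disjoint, so the number of idle indices is at most $\gamma<q$, as claimed.

Hence at least $q$ indices $s\in T$ are not idle. For each of them choose a non-zero functional $\xi_s$ on $\overline V$, homogeneous of some degree in $I_s$, with $\xi_sX=0$. The space $\xi_sY$ embeds in the dual of $\overline V_{J_s}$, so it has dimension at most $h$. Lemma \ref{lem:round}, applied to $(L,\overline V)$, gives a graded subspace $Y'\subseteq Y$ with $\dim Y/Y'\le dh$ and $\xi_sY'\ne\xi_sY$ for all these $s$.

Suppose that $Y'|_s=Y|_s$ for one of these indices. Then for each $y\in Y$ there is $y'\in Y'$ with $\mathrm{pr}_s\circ(y-y')=0$ on $V$. The same equality holds on $\overline V$, whence $\xi_sy=\xi_sy'$. This contradicts $\xi_sY'\ne\xi_sY$. So $\dim Y'|_s<\dim Y|_s$ for at least $q$ indices $s\in T$, which proves $(*)$.
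\end{proof}

\subsection{Optimal weights}\label{sub:weights}
Let $\g$ and $V$ be as in Theorem \ref{thm:structure}. We choose a filtration of $\g$ by minimising a convex function. This device, and the uniqueness argument that comes with it, are modelled on Kempf's theory of optimal one-parameter subgroups \cite{Ke}.

A \textit{weighted basis} is a basis $(x_i)$ of $\g$ together with weights $v_i\in(0,1]$. The weight of a word $x_{i_1}\cdots x_{i_r}$ is $v_{i_1}+\dots+v_{i_r}$, and the word is \textit{non-zero} if it acts on $V$ by a non-zero operator. Non-zero words have length less than $\dim V$. The \textit{height} $b$ of the weighted basis is the largest weight of a non-zero word, the empty word included. We put
\[
\Phi=b-\sum_i\log v_i .
\]
The subspaces $\g^v=\mathrm{span}\{x_i:v_i\ge v\}$ form a decreasing filtration of $\g$. Both $b$ and $\Phi$ depend only on this filtration, since $b$ is the largest sum $u_1+\dots+u_r$ with $\g^{u_1}\cdots\g^{u_r}V\ne0$.

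\begin{lemma}\label{lem:optimal}
The function $\Phi$ attains its minimum, at a unique filtration. A weighted basis attaining the minimum has at most $b$ vectors of weight less than $1$.
\end{lemma}

\begin{proof}
For a fixed basis, $b$ is the maximum of finitely many linear functions of $(v_i)$. Thus $\Phi$ is continuous and strictly convex, and it tends to infinity when some $v_i$ tends to $0$. So it has a minimum. This function depends on the basis only through the set of index sequences of non-zero words, for which there are finitely many possibilities. Hence the minimum over all bases is attained. Two minimising filtrations have a common adapted basis, and by strict convexity they coincide.

Suppose that exactly $l$ weights of a minimising basis are less than $1$. Multiply them by $e^\varepsilon$, with $\varepsilon>0$ small. The height becomes at most $e^\varepsilon b$, so minimality gives $(e^\varepsilon-1)b-\varepsilon l\ge0$. Letting $\varepsilon\to0$ we obtain $l\le b$.
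\end{proof}

\begin{proposition}\label{prop:height}
A weighted basis minimising $\Phi$ has height $b\le37\,n^{8/9}$.
\end{proposition}

\begin{proof}
We may assume that $b\ge16$. Let $L$ be the vector space $\g$, graded by $\deg x_i=v_i$. Every homogeneous basis of $L$ defines the same filtration, and so is again minimising.

Let $V^t$ be the sum of the images of the words of weight at least $t$, and let $V'=\bigoplus_{0\le t\le b}V'_t$ be the associated graded space of this decreasing filtration. An element of $L_v$ acts on $V'$ by its symbol of degree $v$. We have $V'_t\subseteq LV'$ for $t>0$. By Lemma \ref{lem:symbols}, these symbols generate a Lie algebra of dimension at most $n$.

Put $\tau=\lceil\sqrt b\,\rceil$, so that $\sqrt b\le\tau\le2\sqrt b$. There are more than $b/(2\tau)$ disjoint intervals $[j\tau,(j+1)\tau)$ with $j$ an integer and $0\le j\tau\le b/2$. Hence there is $t_0\in[0,b/2]$ with
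\[
\dim V'_{[t_0,t_0+\tau)}\le 2n\tau/b .
\]
Put $W_t=V'_{t_0+t}$ for $t\ge0$. Since the degrees in $L$ are at most $1$, we have $W_t\subseteq LW$ for $t\ge1$. Thus $(L,W)$ is a graded action of size $n$, and its constant \eqref{eq:d} satisfies
\[
d\le\frac{2n\tau}b+\frac n\tau\le\frac{5n}{\sqrt b}.
\]
Put $q=\lfloor b/16\rfloor\ge b/32$. Let $L=X\oplus Y$ be given by Proposition \ref{prop:cut} for $(L,W)$, so that
\begin{equation}\label{eq:dimX}
\dim X\le\frac{10\,n^4}{q^3\sqrt b}.
\end{equation}
Replace the basis $(x_i)$ by a union of homogeneous bases of $X$ and $Y$.

Let $u$ be a non-zero word of weight exactly $b$. We claim that its letters from $X$ have total weight at least $q$. As $V^t=0$ for $t>b$, the word $u$ induces a non-zero map $V'_0\to V'_b$. Apply its letters one at a time to a vector on which this map does not vanish. The first vector obtained whose degree is at least $t_0$ lies in $W_{<1}$. Together with the remaining letters it forms a path in $W$ with non-zero value, of degree $b-t_0\ge b/2\ge8q$. This path has cost at least $q$, which proves the claim.

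Now multiply the weights of the basis vectors in $X$ by $e^{-\varepsilon}$. Each non-zero word of weight $b$ loses at least $(1-e^{-\varepsilon})q$. The other non-zero words are finitely many and have weight less than $b$. So, for small $\varepsilon>0$, the new height is at most $b-(1-e^{-\varepsilon})q$. By minimality,
\[
\varepsilon\dim X-(1-e^{-\varepsilon})q\ge0,
\]
and letting $\varepsilon\to0$ gives $q\le\dim X$. By \eqref{eq:dimX} we get $q^4\sqrt b\le10n^4$. Therefore
\[
b^{9/2}\le10\cdot2^{20}\,n^4<37^{9/2}\,n^4. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Take a weighted basis minimising $\Phi$, of height $b$, and put $k=\lfloor b\rfloor$. By Proposition \ref{prop:height}, $k\le37n^{8/9}$. Let $\fa$ be the ideal generated by the subspace $\g^1$, that is, by the basis vectors of weight $1$. By Lemma \ref{lem:optimal} its codimension is at most $k$.

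Every element of $\fa$ acts on $V$ as a linear combination of words containing a letter of weight $1$. A product of $k+1$ elements of $\fa$ thus acts as a combination of words of weight at least $k+1>b$. Hence $\fa^{k+1}V=0$.

If $V$ is the adjoint module, the automorphisms of $\g$ preserve $\Phi$. They therefore fix the unique minimising filtration, and so they preserve $\fa$.
\end{proof}

\begin{remark}
The exponent $8/9$ cannot be replaced by a number smaller than $1/2$. Indeed, take $\g=\mathfrak{sl}_2(\mathbb C)\otimes t\mathbb C[t]/(t^{c+1})$, of dimension $3c$. An ideal of codimension $k$ contains the $(k+1)$-st term of the lower central series, which has class $\lfloor c/(k+1)\rfloor$.
\end{remark}

\section{Faithful representations of subexponential dimension}\label{sec:upper}

\noindent An ideal of small codimension and small class yields a small faithful module. This principle is due to Moens \cite{Mo} and builds on \cite{Bi,BM}. We include a proof of the version that we need, which holds over any field.

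\begin{lemma}\label{lem:pbw}
Let $\h$ be nilpotent of dimension $n$ and class $c$, and let $\fa$ be an ideal of codimension $k$ and class at most $m$. There is a two-sided ideal $J$ of $U=U(\h)$ such that
\[
(\h U)^{c+1}\subseteq J\subseteq\h U,\qquad\h\cap J=0,\qquad\dim U/J\le(n+1)^{k+m}.
\]
Every derivation of $\h$ which preserves $\fa$ also preserves $J$.
\end{lemma}

\begin{proof}
Let $\h=\h_1\supseteq\h_2\supseteq\cdots$ and $\fa=\fa_1\supseteq\fa_2\supseteq\cdots$ be the lower central series, and put $\fa_0=\h$. Then $[\h_i,\h_j]\subseteq\h_{i+j}$ and $[\fa_i,\fa_j]\subseteq\fa_{i+j}$. Let $J$ be the sum of the subspaces
\[
\h_{i_1}\cdots\h_{i_r}\quad(i_1+\dots+i_r>c)\qquad\text{and}\qquad\fa_{j_1}\cdots\fa_{j_r}\quad(j_1+\dots+j_r>m).
\]
It is a two-sided ideal between $(\h U)^{c+1}$ and $\h U$, and it is stable under the derivations which preserve $\fa$.

Choose an ordered basis of $\h$ adapted to both filtrations. Each basis vector, and hence each word, has an $\h$-weight and an $\fa$-weight. Rewriting a word in terms of ordered monomials decreases neither weight. So $J$ is spanned by the ordered monomials of $\h$-weight greater than $c$ or of $\fa$-weight greater than $m$. No basis vector is such a monomial, so $\h\cap J=0$ by the Poincar\'e--Birkhoff--Witt theorem. An ordered monomial outside $J$ has at most $m$ factors from $\fa$, and it contains each of the other $k$ basis vectors at most $c\le n$ times. There are at most $(n+1)^m(n+1)^k$ such monomials.
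\end{proof}

We can now prove the main result. Put
\[
D(n)=(n+1)^{75\,n^{8/9}}.
\]

\begin{theorem}\label{thm:main}
Let $\g$ be a Lie algebra of dimension $n\ge1$.
\begin{itemize}
\item[1)] If $\g$ is nilpotent of class $c$, over any field, then it is a Lie subalgebra of an associative algebra $R$ with $R^{c+1}=0$ and $1+\dim R\le D(n)$. In particular, $\mu(\g)\le D(n)$ and $\pi(\g)\le D(n)$.
\item[2)] If $\g$ is any complex Lie algebra and $r$ is the dimension of its solvable radical, then $\mu(\g)\le n+D(r)$.
\end{itemize}
\end{theorem}

\begin{proof}
1) Theorem \ref{thm:structure}, applied to the adjoint module, gives an ideal $\fa$ of codimension at most $k$ and class at most $k+1$, where $2k+1\le75n^{8/9}$. Let $J$ be as in Lemma \ref{lem:pbw}, and put $R=\g U(\g)/J$. Then $\g\subseteq R$, and $\g$ acts faithfully by left multiplication on $U(\g)/J=\Bbbk\oplus R$. This space has dimension at most $D(n)$.

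2) Embed $\g$ in $\fq\ltimes\h$ as in Theorem \ref{thm:neretin}. We may assume that $\h\ne0$. Apply the construction of 1) to $\h$, choosing $\fa$ stable under all automorphisms. If $\partial$ is a derivation of $\h$, then $\fa$ is stable under $\exp(s\partial)$ for all $s\in\mathbb C$, and hence under $\partial$. So $J$ is stable under all derivations. Thus $\fq\ltimes\h$ acts on $M=U(\h)/J$, with $\fq$ acting by derivations and $\h$ by left multiplication. An element $(\partial,x)$ sends $1$ to $x$, so the kernel of this action lies in $\fq$. The direct sum of $M$ and a faithful module of the quotient $\fq$ is therefore faithful. It can be chosen of dimension at most $D(r)+n$.
\end{proof}

\subsection{Connection with pre-Hopf algebras and braces}
By Proposition \ref{prop:envelope} we obtain the following bound for envelopes.

\begin{corollary}
Every complex Lie algebra of dimension $n$ has a pre-Hopf envelope $H$ with
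\[
\dim P(H)\le\big(n+D(n)\big)^2=\exp\big(O(n^{8/9}\log n)\big).
\]
\end{corollary}

Recall that a nilpotent ring $R$ is a brace with multiplicative group $1+R$. We use the Lazard and Mal'cev correspondences, see \cite[Chapters 9 and 10]{Kh}. For earlier bounds in the setting of 2) below we refer to \cite{GW}.

\begin{corollary}
The following statements hold for $n\ge1$.
\begin{itemize}
\item[1)] Every group of order $p^n$, exponent $p$ and class less than $p$ embeds in the multiplicative group of a brace of order at most $p^{D(n)}$.
\item[2)] Every finitely generated torsion-free nilpotent group of Hirsch length $n$ embeds in a group of unitriangular integer matrices of size at most $D(n)$.
\end{itemize}
\end{corollary}

\begin{proof}
In case 1) the group is obtained by the Baker--Campbell--Hausdorff formula from an $n$-dimensional Lie algebra over $\mathbb F_p$ of class $c<p$. The algebra $R$ of Theorem \ref{thm:main} satisfies $R^p=0$, so the exponential map is defined on it and embeds the group in $1+R$.

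In case 2) the same argument applies to the rational Lie algebra of the group. It gives an embedding in a group of unitriangular rational matrices of size $1+\dim R$. Conjugation by a suitable diagonal matrix clears the denominators of the finitely many generators.
\end{proof}

\section{Examples in positive characteristic}\label{sec:lower}

\noindent We now prove the lower bound in \eqref{eq:twosided}. Let $\Bbbk$ have characteristic $p=2m+1\ge5$, and put $A=\Bbbk[t]/(t^p)$. The derivative $f\mapsto f'$ is well defined on the matrix algebra $M_{3m}(A)$. Let $\mathrm{res}(f)$ be the coefficient of $t^{p-1}$ in the trace of $f$. This functional vanishes on commutators and on derivatives. Hence
\[
[f,g]=fg-gf+\mathrm{res}(f'g)\,z
\]
defines a central extension $M_{3m}(A)\oplus\Bbbk z$. It is an instance of the standard central extensions of current algebras, see \cite{KL}. Writing $E_{ij}$ for the matrix units, we consider the subalgebra
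\[
\g_p=\mathrm{span}\{E_{ij}: i\le2m<j\}\ \oplus\ tM_{3m}(A)\ \oplus\ \Bbbk z .
\]
Its matrix part is a nilpotent associative algebra, so $\g_p$ is nilpotent. Moreover, $\dim\g_p\le9m^2p+1\le3p^3$.

The key point is that $z$ lies in an ideal generated by long products of commuting elements.

\begin{proposition}\label{prop:identity}
The element $z$ belongs to the two-sided ideal of $U(\g_p)$ generated by the products
\begin{equation}\label{eq:products}
(E_{i_1j_1}t)(E_{i_2j_2}t)\cdots(E_{i_mj_m}t),\qquad\{i_1,j_1,\dots,i_m,j_m\}=\{1,\dots,2m\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $S\subseteq\mathbb Z/p$ with $2\le|S|\le p-1$, and let $\iota\colon S\to\{1,\dots,p-1\}$ be injective. For $u\in S$, let $u^-$ and $u^+$ be its predecessor and successor in the cyclic order of $S$, and let $a_u\in\{1,\dots,p-1\}$ represent $u^+-u$. Put
\[
b_u=E_{\iota(u)\iota(u^+)}\,t^{a_u}\in\g_p .
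\]
For a non-constant $x\in\{0,1\}^S$, multiply the elements $b_u$ in $U(\g_p)$, each once, so that $b_{u^-}$ stands to the left of $b_u$ if $x_u=1$ and to the right of $b_u$ if $x_u=0$. Such an order exists because $x$ is not constant. Any two such orders differ by exchanges of factors which are not cyclic neighbours, and these commute. Let $W(S,\iota,x)$ be this product, multiplied by $(-1)^{\#\{u\,:\,x_u=0\}}$.

Let $g$ be a multilinear polynomial in the variables $x_u$, $u\in S$, vanishing at the constant points $\mathbf 0$ and $\mathbf 1$. Define $\EE_S[g]\in U(\g_p)$ as the average, over all injections $\iota$, of
\[
\sum_{x\text{ non-constant}}g(x)\,W(S,\iota,x).
\]
The average makes sense because the number of injections divides $(p-1)!$. We need three properties.

First, suppose that $|S|\ge3$ and that $g$ does not involve $x_u$. Then
\begin{equation}\label{eq:marginal}
\EE_S[g]=\EE_{S\setminus\{u\}}[g].
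\end{equation}
Indeed, only those $x$ which are non-constant on $S\setminus\{u\}$ contribute. Since $\iota(u^-)\ne\iota(u^+)$, the factor attached to $u^-$ for the set $S\setminus\{u\}$ equals $b_{u^-}b_u-b_ub_{u^-}$. Substituting this expression shows that each term $W$ for $S\setminus\{u\}$ is the sum of the two terms $W$ for $S$ obtained by putting $x_u=1$ and $x_u=0$. Averaging gives \eqref{eq:marginal}.

Second, for $S=\{u,v\}$ the points $(x_u,x_v)=(1,0)$ and $(0,1)$ give $W=-b_vb_u$ and $W=-b_ub_v$, respectively. Moreover, $[b_u,b_v]=a_uz$. Using \eqref{eq:marginal}, we get for every $S$ containing $u$ and $v$
\begin{equation}\label{eq:edge}
\EE_S[x_u-x_v]=(v-u)\,z .
\end{equation}

Third, let $\theta$ be the substitution $x_u\mapsto x_{u+1}$. Translation does not change the numbers $a_u$, so
\begin{equation}\label{eq:shift}
\EE_{S+1}[\theta g]=\EE_S[g].
\end{equation}

Let $\mathcal P$ be the span of the monomials $x^S=\prod_{u\in S}x_u$, for $S$ a non-empty proper subset of $\mathbb Z/p$. Define a linear map $\lambda\colon\mathcal P\to U(\g_p)$ by
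\[
\lambda(x_v)=-vz,\qquad\lambda(x^S)=\EE_S[x^S-x_v]-vz\quad(|S|\ge2,\ v\in S).
\]
By \eqref{eq:edge} this does not depend on $v$. By \eqref{eq:marginal} and \eqref{eq:edge}, we have $\EE_S[x^{S'}-x_v]=\lambda(x^{S'}-x_v)$ whenever $\emptyset\ne S'\subseteq S$ and $v\in S$. These differences span the domain of $\EE_S$, so $\lambda$ extends every $\EE_S$. By \eqref{eq:shift}, $\lambda(\theta x^S)=\lambda(x^S)-z$. Therefore
\begin{equation}\label{eq:lambda}
\lambda(G-\theta G)=G(\mathbf 1)\,z\qquad\text{for all }G\in\mathcal P .
\end{equation}

Now take $S=\{1,\dots,p-1\}$, and let
\[
\alpha=x_1(1-x_2)\cdots x_{p-2}(1-x_{p-1}),\qquad\beta=(1-x_1)x_2\cdots(1-x_{p-2})x_{p-1}
\]
be the indicator functions of the two alternating points of $\{0,1\}^S$. Put
\[
G=x_0\beta-(1-x_0)\alpha-2(-1)^m\,x_0x_1\cdots x_{p-1}.
\]
The constant term of $G$ and its coefficient of $x_0\cdots x_{p-1}$ both vanish, so $G\in\mathcal P$. We have $\theta(x_0\beta)=x_0\alpha$ and $\theta((1-x_0)\alpha)=(1-x_0)\beta$, whence $G-\theta G=\beta-\alpha$. Thus \eqref{eq:lambda} gives
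\[
\EE_S[\beta]-\EE_S[\alpha]=-2(-1)^m z .
\]
For each of the two alternating points, $W(S,\iota,x)$ is, up to sign, the product in one order or the other of $b_1b_3\cdots b_{p-2}$ and $b_2b_4\cdots b_{p-1}$. The first of these is of the form \eqref{eq:products}. Since $2\ne0$ in $\Bbbk$, the proposition follows.
\end{proof}

We conclude by taking commutators, as in Joseph's proof of Bernstein's inequality for the Weyl algebra, see \cite[Chapter 9]{Co}.

\begin{theorem}\label{thm:lower}
Every $\g_p$-module on which $z$ acts non-trivially has dimension at least $2^{(p-1)/4}$.
\end{theorem}

\begin{proof}
Let $M$ be such a module. By Proposition \ref{prop:identity}, some product \eqref{eq:products} acts on $M$ by a non-zero operator. For $1\le\nu\le m$ put
\[
P_\nu=E_{i_\nu,\,2m+\nu},\qquad Q_\nu=E_{2m+\nu,\,j_\nu}\,t,\qquad\text{so that}\quad[P_\nu,Q_\nu]=E_{i_\nu j_\nu}t .
\]
Elements attached to different values of $\nu$ involve disjoint sets of indices, so they commute.

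Consider the $2^m$ products $R_1\cdots R_m$ with $R_\nu\in\{P_\nu,Q_\nu\}$. Fix one of them, and let $R'_\nu$ be the other element of $\{P_\nu,Q_\nu\}$. The operator $\mathrm{ad}(R'_1)\cdots\mathrm{ad}(R'_m)$ sends the fixed product to $\pm$ the product \eqref{eq:products}, and it annihilates all the others. Hence the $2^m$ products are linearly independent in $\mathrm{End}(M)$, and $(\dim M)^2\ge2^m$.
\end{proof}

\begin{corollary}
The inequalities \eqref{eq:twosided} hold for large $n$. They also hold, with suitable constants, when $\mu(\g)$ is replaced by $\pi(\g)$ in the definition of $\mu(n)$.
\end{corollary}

\begin{proof}
The upper bound is 1) of Theorem \ref{thm:main}. By Bertrand's postulate, for large $n$ there is a prime $p\ge5$ with $\frac13(n/3)^{1/3}\le p\le(n/3)^{1/3}$. Then $\dim\g_p\le n$, and Theorem \ref{thm:lower} gives the lower bound. The last statement follows from Proposition \ref{prop:envelope}.
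\end{proof}

\end{document}
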